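\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\aabs}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Ric}{Ric}

\title[Scattering rigidity in pseudo-Riemannian geometry]{Scattering rigidity and the Calder\'on problem in pseudo-Riemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the scattering relation of null geodesics determines a smooth pseudo-Riemannian metric up to a diffeomorphism and a conformal factor if the signature $(n_1,n_2)$ satisfies $n_1\geq3$ and $n_2\geq2$ or vice versa.
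One of the two metrics compared is assumed to have convex boundary and a convex foliation.
The other one only needs to have the same Taylor series at the boundary.
We deduce that the Cauchy data of the ultrahyperbolic Laplace--Beltrami operator determine such a metric up to isometry among non-trapping metrics with that Taylor series.
The proofs combine Fourier analysis on the light cone of a hypersurface with an iteration over exponential weights.
\end{abstract}

\maketitle

\section{Introduction}

We ask whether an unknown pseudo-Riemannian metric can be recovered from the way null geodesics or waves enter and leave a domain.
We give a positive answer in three settings:
\begin{itemize}
\item
Near a convex point of a hypersurface.
The metric is known on one side, and short null geodesics determine its conformal class on the other side.
This is section~\ref{sec:local}.
\item
On a compact manifold with a convex foliation.
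The scattering relation of null geodesics determines the conformal class everywhere.
This is section~\ref{sec:global}.
\item
On the same manifolds, with the Cauchy data of the Laplace--Beltrami operator as the measurement.
Now the conformal factor is determined too.
This is section~\ref{sec:calderon}.
\end{itemize}

A metric~$g$ has signature $(n_1,n_2)$ if it has~$n_1$ positive and~$n_2$ negative eigenvalues.
We write $n=n_1+n_2$, and all metrics are smooth.
A vector $v\neq0$ is null if $g(v,v)=0$ and spacelike if $g(v,v)>0$.
When $n_1,n_2\geq2$, the Laplace--Beltrami operator~$\Box_g$ is called ultrahyperbolic.
We assume throughout that
\begin{equation}
n_1\geq3\quad\text{and}\quad n_2\geq2.
\end{equation}
Since~$g$ can be replaced with~$-g$, this covers every ultrahyperbolic signature except $(2,2)$.
We prove nothing in signature $(2,2)$ or in Lorentzian signature.

We call a function~$\phi$ \emph{null convex} at a point if $\der\phi\neq0$ there and $\nabla^2\phi(v,v)>0$ for all null vectors~$v$ with $\der\phi(v)=0$.
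If this holds everywhere, every critical point of~$\phi$ along a null geodesic is a strict minimum, so there is at most one.
Null convexity and unparametrized null geodesics depend only on the conformal class of the metric.

\subsection{Methods and results}

Theorem~\ref{thm:local} is the local result and theorem~\ref{thm:global} the global one.
The two metrics need not be close to each other, analytic or symmetric in any way, and conjugate points are allowed.
In particular, every metric on a ball which is $C^1$-close to the flat one is scattering rigid among all metrics with the same Taylor series at the boundary.
We always assume this Taylor series to be known.
Theorem~\ref{thm:calderon} gives uniqueness in the anisotropic Calder\'on problem for~$\Box_g$.

Our starting point is an idea of Ilmavirta~\cite{I}.
If both indices of the signature are at least two, then the light cone is connected and every covector annihilates a null vector.
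Moreover, the Riemannian commutator formula, which turns vertical derivatives into horizontal ones, survives on the light cone bundle.
He used these facts to invert the null X-ray transform for known flat and product metrics.
We apply them to the light cone of a convex hypersurface, whose signature is $(n_1-1,n_2)$.
The first fact gives lemma~\ref{lma:plane}, and an integrated form of the second gives lemma~\ref{lma:decay}.
Together they yield an estimate with an exponential weight~$e^{\tau y}$ for the linearized problem.

This estimate loses derivatives and powers of~$\tau$, so the nonlinear terms cannot be absorbed for a fixed~$\tau$.
We compare different values of~$\tau$ instead.
The weighted size~$\Lambda(\tau)$ of the difference of the metrics satisfies, up to an exponentially small error,
\begin{equation}
\Lambda(3\tau/2)\leq\tau^C\Lambda(\tau)^{3/2}.
\end{equation}
This improves superpolynomial decay to exponential decay, which means that the metrics agree beyond the hypersurface.

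\subsection{Related results}

The Riemannian counterpart of theorems~\ref{thm:local} and~\ref{thm:global} is due to Stefanov, Uhlmann and Vasy~\cite{SUV2}.
For metrics that agree outside the hypersurface, their local theorem is a special case of theorem~\ref{thm:local}; see section~\ref{sec:remarks}.
In Lorentzian geometry Stefanov has proved scattering rigidity results for stationary~\cite{S1} and analytic~\cite{S2} metrics.
Eptaminitakis and Stefanov~\cite{ES} study general Hamiltonian systems, where the natural gauge consists of canonical transformations of the phase space.

A solution of the smooth elliptic anisotropic Calder\'on problem was recently announced in~\cite{O}.
For the Lorentzian problem, Oksanen, Rakesh and Salo proved rigidity of the Minkowski metric~\cite{ORS1} and semiglobal uniqueness~\cite{ORS2}.

The ultrahyperbolic results that we know concern linear problems.
Besides~\cite{I}, there is the analysis of the flat null X-ray transform by Agrawal and Stefanov~\cite{AS} and the analytic support theorem of Mazzucchelli, Salo and Tzou~\cite{MST}.
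Oksanen, Salo, Stefanov and Uhlmann~\cite{OSSU} showed that the Cauchy data of an operator of real principal type determine its scattering relation.
This leaves the problem of recovering the metric from that relation.
To our knowledge it has been open in every ultrahyperbolic signature, even when one of the metrics is flat.

Several of our tools are borrowed.
Almost tangential geodesics and exponential weights come from Uhlmann and Vasy~\cite{UV}, their use for tensors from~\cite{SUV1}, the parabolic scaling from Vasy~\cite{V}, and layer stripping from~\cite{UV,SUV2}.
We prove H\"older estimates by blow-up as Simon does~\cite{Si}.
Controlling a quadratic error by interpolation is a standard device~\cite{SU}, and solutions of the eikonal equation are used to build the diffeomorphism also in~\cite{ORS1}.

\section{Scattering rigidity near a convex hypersurface}
\label{sec:local}

Two points close to a given point~$x_0$ are joined by a unique short geodesic.
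We call them \emph{null separated} if this geodesic is null.

\begin{theorem}
\label{thm:local}
Let~$g$ and~$\tilde g$ be metrics of signature $(n_1,n_2)$ near a point~$x_0$, with $n_1\geq3$ and $n_2\geq2$.
Let $\phi(x_0)=0$, and suppose that, with respect to~$g$, the function~$\phi$ is null convex and has spacelike gradient at~$x_0$.
Assume the following near~$x_0$:
\begin{enumerate}
\item
$\tilde g=g$ in $\{\phi\geq0\}$.
\item
Points of $\{\phi>0\}$ which are null separated for~$\tilde g$ are null separated for~$g$.
\end{enumerate}
Then there is a diffeomorphism~$\Psi$ between neighborhoods of~$x_0$ which is the identity in $\{\phi\geq0\}$ and for which~$\Psi^*\tilde g$ is conformal to~$g$.
\end{theorem}

The positive constants~$C$ and~$c$ below may change from line to line.
They never depend on the large parameter~$\tau$.

\subsection{Coordinates and scaling}
\label{sec:coordinates}

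Take coordinates centered at~$x_0$ and subtract from~$\phi$ a positive multiple of~$\abs{x}^2$ so small that the result is still null convex at~$x_0$.
Let $x=(y,z)\in\R\times\R^{n-1}$ be Gaussian normal coordinates for the zero set of this new function, with~$y$ having its sign.
Near the origin
\begin{equation}
\label{eq:cap}
g=\der y^2+k(y,z)
\quad\text{and}\quad
\{\phi\leq0\}\subset\{y\leq-c\abs{x}^2\}.
\end{equation}
We may assume that $k_0=k(0)$ is the form $\abs{w'}^2-\abs{w''}^2$, where $w=(w',w'')\in\R^{n_1-1}\times\R^{n_2}$.
Geodesics satisfy $\ddot y=\alpha(\dot z,\dot z)$, where $\alpha=\frac12\partial_yk$.
By null convexity~$\alpha$ is positive on the null vectors of~$k$.

For a symmetric two-tensor~$f$, let~$\tr f$ be the trace of its $zz$-block with respect to~$k_0$.
Let~$E$ be the space of symmetric matrices with $\tr f=0$, and write
\begin{equation}
\pi_gf=f-\frac{\tr f}{\tr g}g\in E.
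\end{equation}
We denote symmetrized products, partial derivatives and covariant derivatives by~$\odot$, $\partial^s$ and~$\nabla^s$.
The index~$0$ on a tensor component refers to~$y$.
The H\"older spaces $C^{1/2}$ and $C^{3/2}=C^{1,1/2}$ are taken over~$\R^n$.

For a point~$p$ we regard $k_p=k(p)$ and $\alpha_p=\alpha(p)$ as constant tensors on~$\R^n$ with no $y$-components.
We define an operator on one-forms by
\begin{equation}
D_pW=\pi_{k_p}(\partial^sW-\der y\odot W+W_0\alpha_p).
\end{equation}
Let~$d_p(\xi)$ be its symbol at $\xi=(\sigma,\eta)\in\R\times\R^{n-1}$.
The principal part is $d_p'(\xi)W=\pi_{k_p}(i\xi\odot W)$.
The components of~$d_p(\xi)W$ with an index~$0$ are
\begin{equation}
\label{eq:normal}
(i\sigma-1)W_0
\quad\text{and}\quad
\tfrac12\big((i\sigma-1)W_j+i\eta_jW_0\big),
\end{equation}
and they depend bijectively on $W\in\C^n$.

\begin{lemma}
\label{lma:Q}
There is a bounded convolution operator $Q\colon C^{1/2}\to C^{3/2}$ with compactly supported kernel so that $1-QD_0$ has norm at most~$\frac14$ on~$C^{3/2}$.
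Its symbol~$q$ is classical of order~$-1$.
\end{lemma}

\begin{proof}
By~\eqref{eq:normal} the symbol~$d_0(\xi)$ is injective.
So is~$d_0'(\xi)$ for $\xi\neq0$, since $\xi\odot W$ has rank at most two and~$k_0$ has rank at least four.
Therefore $(d_0^*d_0)^{-1}d_0^*$ is a classical symbol of order~$-1$, and it defines a left inverse $C^{1/2}\to C^{3/2}$ of~$D_0$.
Outside any neighborhood of the origin its kernel agrees with a Schwartz function.
Cutting the kernel off far away changes it by an arbitrarily small Schwartz function.
\end{proof}

We write~$q'$ for the principal part of~$q$.

We next extend the metric in the $z$-directions.
For a small $r>0$, let $z\mapsto\hat z$ be a smooth compactly supported map of~$\R^{n-1}$ into the ball of radius~$r$, with $\hat z=z$ for $\abs{z}\leq r/2$.
We replace $k(y,z)$ with $k(y,\hat z)$ on the slab $\abs{y}\leq r$.
Then~$k$ and~$\alpha$ are everywhere within~$Cr$ of their values at the origin, and there is a smooth matrix function~$A$ of $(y,\hat z)$ with $A^TkA=k_0$.

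Let
\begin{equation}
\Theta=\{(\mu,w)\in\R\times\R^{n-1};\abs{\mu}<1,\ 1<\abs{w}<2,\ k_0(w,w)=0\}.
\end{equation}
For $(\nu,w)\in\Theta$ the vector
\begin{equation}
V(p,\nu,w)=\Big(\nu,A(p)\big(w',(1+\nu^2\abs{w''}^{-2})^{1/2}w''\big)\Big)
\end{equation}
is null at~$p$.
Let~$\beta$ be the geodesic with this initial vector, and set
\begin{equation}
If(p,\nu,w)=\int_{-L}^Lf(\dot\beta(t),\dot\beta(t))\,\der t.
\end{equation}
We only use $\abs{y(p)}\leq3\delta$ and $\abs{\nu}\leq\eps\coloneqq\tau^{-1/2}$.
The numbers $r$, $L$, $\delta$ and~$\eps$ are chosen small, in this order, and all but~$\eps$ are then kept fixed.
We can thus arrange that for $\abs{t}\leq L$
\begin{equation}
\label{eq:convex}
y(\beta(t))\geq y(p)+\nu t+ct^2\geq y(p)-C/\tau,
\qquad
y(\beta(\pm L))>3\delta,
\end{equation}
and that the Jacobian of~$\exp_p$ at~$tV$ is at least~$\frac12$.
We can also arrange that those~$\beta$ which meet the cap $\{-\delta\leq y\leq-c\abs{x}^2\}$ stay in a prescribed neighborhood of the origin, where the metric has not been modified.

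Now let $S(y,z)=(\eps^2y,\eps z)$ and
\begin{equation}
g_\eps=\eps^{-2}S^*g=\eps^2\der y^2+k\circ S.
\end{equation}
For $\theta=(\mu,w)\in\Theta$ the vector $v(x,\theta)=\eps S^{-1}V(Sx,\eps\mu,w)$ is null for~$g_\eps$ at~$x$.
Applying Taylor's formula to the exponential map of~$g$, we see that the corresponding $g_\eps$-geodesic is
\begin{equation}
\label{eq:gamma}
\gamma(t)=x+tv+t^2b(x,v,t),
\qquad
\abs{t}\leq L/\eps.
\end{equation}
Here~$v$, $b$ and all their derivatives are bounded uniformly in~$\eps$, and the $y$-component of~$b$ is at least~$c$.
If $\eps\to0$ and the values of $k,\alpha,A$ at~$Sx$ converge to those at a point~$p$, then
\begin{equation}
\label{eq:limit}
v\to v_p(\theta)\coloneqq(\mu,A(p)w)
\quad\text{and}\quad
b\to\big(\tfrac12\alpha_p(v_p,v_p),0\big),
\end{equation}
locally uniformly in~$t$.

For an $E$-valued function~$F$ we define the weighted transform
\begin{equation}
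TF(x,\theta)=\int_{-L/\eps}^{L/\eps}a\cdot F(\gamma(t))\,\der t,
\qquad
a=e^{y(x)-y(\gamma(t))}\dot\gamma(t)\otimes\dot\gamma(t),
\end{equation}
where $\abs{y(x)}\leq3\delta\tau$.
The amplitude~$a$ and its derivatives are $O(e^{-ct^2})$.

Using the connection of~$g_\eps$, let
\begin{equation}
DW=\pi_{g_\eps}\big(e^y\nabla^s(e^{-y}W)\big).
\end{equation}
If~$W$ is supported in $\abs{y}\leq2\delta\tau$, then $TDW=0$ by the fundamental theorem of calculus.
The Christoffel symbols of~$g_\eps$ are $\Gamma^0_{ij}=-\alpha_{ij}\circ S$ and others of size~$O(\eps)$.
Hence the coefficients of $D-D_0$ have $C^1$ norm at most $Cr+C_r\eps$.
For small~$r$ and~$\eps$ lemma~\ref{lma:Q} gives
\begin{equation}
\label{eq:QD}
\aabs{(1-QD)W}_{C^{3/2}}\leq\tfrac12\aabs{W}_{C^{3/2}}
\end{equation}
for such~$W$.
The same holds for every~$D_p$ with no condition on the support.
Testing it on plane waves shows that
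\begin{equation}
\label{eq:invertible}
q(\xi)d_p(\xi)\text{ and, for $\xi\neq0$, }q'(\xi)d_p'(\xi)\text{ are invertible.}
\end{equation}

We define~$I$ and~$T$ also on scalar functions by omitting the velocities.
In this \emph{scalar case} we take $E=\R$ and set~$Q$, $D$ and~$D_p$ equal to zero.
It is only needed in section~\ref{sec:calderon}.

\subsection{Vector fields and commutators}

Let~$Y$ be a coordinate vector field in a chart of~$\Theta$.
It is a vertical vector field on the light cone bundle, and the corresponding horizontal one is $H=(Yv)\cdot\partial_x$.
Fix~$\chi(\theta)$, smooth and compactly supported in the chart, and $\rho\in C_0^\infty(\R^n)$.
For a point~$x_*$ within unit distance of $\{\abs{y}\leq2\delta\tau\}$ and $0<\lambda\leq1$, let
\begin{equation}
\psi(x,\theta)=\lambda^{-n}\rho\big((x-x_*)/\lambda\big)\chi(\theta).
\end{equation}

\begin{lemma}
\label{lma:decay}
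For every smooth $F\colon\R^n\to E$ and $\abs{t}\leq L/\eps$ we have
\begin{equation}
\abs{\lambda^4\iint\psi H^4[a\cdot F(\gamma(t))]\,\der x\,\der\theta}
\leq
\frac{Ce^{-ct^2}}{(1+\abs{t}/\lambda)^2}\sup_{\spt\psi}\abs{F(\gamma(t))},
\end{equation}
with constants independent of $\eps$, $\lambda$, $x_*$ and~$F$.
\end{lemma}

\begin{proof}
If $\abs{t}\leq\lambda$, it suffices to move~$H^4$ onto~$\psi$.
Suppose $\abs{t}>\lambda$.

If~$J$ is the variation field of a family of null geodesics, then $g_\eps(J,\dot\gamma)$ is constant.
For $J=\partial_\theta\gamma$ this constant is zero because $J(0)=0$.
For $J=H\gamma$ it is $g_\eps(Yv,v)=0$.
By~\eqref{eq:gamma}
\begin{equation}
\partial_\theta\gamma=t(1+t\partial_vb)\partial_\theta v.
\end{equation}
The matrix $1+t\partial_vb$ is conjugate to the differential of the exponential map of~$g$, so its determinant is at least~$\frac12$.
The map~$\partial_\theta v$ is uniformly injective.
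Since $\dim\Theta=n-1$, the range of~$\partial_\theta\gamma$ is all of~$\dot\gamma^\perp$, and
\begin{equation}
\label{eq:HY}
H\gamma=t^{-1}Y_t\gamma
\end{equation}
for a vector field~$Y_t$ in the $\theta$-variables.
By Cramer's rule its coefficients are \emph{tame}, by which we mean that each derivative in $(x,\theta)$ is bounded by a power of $2+\abs{t}$, uniformly in~$\eps$.

Let $u=F(\gamma(t))$.
We claim that~$H^Nu$ is a sum of terms $t^{-j}\partial_x^l\partial_\theta^mu$ with tame coefficients, where
\begin{equation}
2\abs{l}+\abs{m}\leq N
\quad\text{and}\quad
j+\abs{l}\leq N.
\end{equation}
To see this, apply~$H$ to one such term and commute it through to~$u$.
When it reaches~$u$, equation~\eqref{eq:HY} raises~$j$ by one and~$\abs{m}$ by at most one.
The commutator $[H,\partial_x^l\partial_\theta^m]$ raises~$\abs{l}$ by at most one, and only when it lowers~$\abs{m}$.
The claim follows by induction.

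We expand $H^4[a\cdot u]$ in this way and integrate all derivatives off~$u$.
Only $x$-derivatives of~$\psi$ cost a factor~$\lambda^{-1}$.
Since $\abs{l}\leq2$ and $j\leq4-\abs{l}$, each term carries the factor
\begin{equation}
\lambda^{4-\abs{l}}\abs{t}^{-j}\leq(\lambda/\abs{t})^2(1+\abs{t})^4.
\end{equation}
The Gaussian decay of~$a$ absorbs all polynomial growth in~$t$.
\end{proof}

\subsection{Plane waves}

The next lemma is where the signature matters.

\begin{lemma}
\label{lma:plane}
Fix~$p$ and write $v=v_p(\theta)$.
Let $f\in E\otimes\C$ and $\xi=(\sigma,\eta)\in\R^n$.
\begin{enumerate}
\item
Suppose that for every~$v$ of the form $(0,w)$ the parabola $\gamma(t)=(\frac12\alpha_p(w,w)t^2,tw)$ satisfies
\begin{equation}
\label{eq:parabola}
\int_\R e^{i\xi\cdot\gamma-y(\gamma)}f(\dot\gamma,\dot\gamma)\,\der t=0.
\end{equation}
Then~$f$ is in the range of~$d_p(\xi)$.
\item
Suppose that $\xi\neq0$ and that $f(v,v)=0$ at every regular zero of the function $\theta\mapsto\xi\cdot v$.
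Then~$f$ is in the range of~$d_p'(\xi)$.
\end{enumerate}
In the scalar case either assumption implies $f=0$.
\end{lemma}

\begin{proof}
We use the elementary fact that a quadratic form which vanishes on the null cone of an indefinite form is a multiple of that form.
This is true even if the indefinite form is degenerate.

(1)
Elements $d_p(\xi)W$ satisfy~\eqref{eq:parabola}, as the integrand is then the derivative of $e^{i\xi\cdot\gamma-y(\gamma)}W(\dot\gamma)$.
By~\eqref{eq:normal} we may therefore assume that~$f$ has only $zz$-components.
The integral is now~$f(w,w)$ times a nonzero Gaussian integral.
Thus~$f$ is a multiple of~$k_p$, and $\tr f=0$ gives $f=0$.

(2)
Both indices of~$k_p$ are at least two.
Hence its null vectors form a connected analytic manifold, and its restriction to~$\ker\eta$ is indefinite.

If $\sigma\neq0$, all zeros are regular, and $v=(\mu,w)\mapsto w$ identifies~$\ker\xi$ with~$\R^{n-1}$.
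There is a null vector in~$\ker\eta$, and it corresponds to $\mu=0$.
So~$f|_{\ker\xi}$ vanishes on an open piece of the null cone, and by analyticity on all of it.

If $\sigma=0$, then $\ker\xi=\R\times\ker\eta$.
A zero is regular unless~$k_pw$ is parallel to~$\eta$, so the regular zeros are dense among all zeros.
Since~$f(v,v)$ is homogeneous and polynomial in~$\mu$, it again vanishes on the whole null cone of~$k_p$ in~$\ker\xi$.

In both cases~$f$ agrees with a multiple of~$k_p$ on~$\ker\xi$.
The difference has the form $i\xi\odot W$, and so $f=d_p'(\xi)W$.

In the scalar case we only need that the Gaussian integral is nonzero and that a regular zero exists.
\end{proof}

\subsection{Weighted estimates}

We will use Wiener's Tauberian theorem in the following form.
Let $G\in L^\infty(\R^n;E)$ satisfy a family of scalar convolution equations with integrable kernels.
If no nonzero plane wave $e^{i\xi\cdot x}f$ of frequency~$\xi$ satisfies all of them, then $\xi\notin\spt\hat G$.
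For scalar~$G$ this follows from~\cite[Theorem~9.3]{R}.
In general, choose $\dim E$ equations whose symbols are independent at~$\xi$, and multiply by the adjugate matrix in the convolution algebra.

We write~$\aabs{TF}_4$ for the supremum of $\abs{\partial_x^lTF}$ over $\abs{l}\leq4$, $\abs{y(x)}\leq3\delta\tau$ and $\theta\in\Theta$.

\begin{lemma}
\label{lma:holder}
For small~$\eps$, every $F\in C_0^\infty(\{\abs{y}<2\delta\tau\};E)$ satisfies
\begin{equation}
\aabs{F}_{C^{1/2}}\leq C\big(\aabs{TF}_4+\aabs{QF}_{C^{3/2}}\big).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are $\eps_j\to0$ and~$F_j$ with $\aabs{F_j}_{C^{1/2}}=1$ for which both norms on the right tend to zero.
We pass to subsequences freely.
In both cases below we choose points~$x_j$, and we may assume that the values of $k,\alpha,A$ at~$Sx_j$ converge to those at some point~$p$.

\emph{Case 1: $\abs{F_j(x_j)}\geq c$ for some points~$x_j$.}
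The functions $F_j(x_j+\cdot)$ converge locally uniformly to a bounded function $G\neq0$ with $QG=0$.
By~\eqref{eq:limit} and dominated convergence
\begin{equation}
\int_\R e^{-y(\gamma)}G(x+\gamma)(\dot\gamma,\dot\gamma)\,\der t=0
\end{equation}
for all~$x$ and all parabolas~$\gamma$ of lemma~\ref{lma:plane}(1).
After mollification, all of these are convolution equations with integrable kernels.
If a plane wave $e^{i\xi\cdot x}f$ satisfies them, then $f=d_p(\xi)W$ and $q(\xi)f=0$, so $f=0$ by~\eqref{eq:invertible}.
Wiener's theorem gives $G=0$, a contradiction.

\emph{Case 2: $\sup\abs{F_j}\to0$.}
There are points~$x_j$ and~$x_j'$ at a distance $\lambda=\lambda_j>0$ with $\abs{F_j(x_j')-F_j(x_j)}\geq\frac12\lambda^{1/2}$, and necessarily $\lambda\to0$.
The functions
\begin{equation}
G_j(x)=\lambda^{-1/2}\big(F_j(x_j+\lambda x)-F_j(x_j)\big)
\end{equation}
converge locally uniformly to a function $G\neq0$ with $G(0)=0$ and $\abs{G(x)-G(x')}\leq\abs{x-x'}^{1/2}$.
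We derive two families of equations for~$G$.

Let $\kappa\in C_0^\infty(\R^n\setminus0)$.
The Fourier multiplier $\kappa(\lambda\xi)$ maps~$C^{3/2}$ to~$L^\infty$ with norm $O(\lambda^{3/2})$.
Applying it to~$QF_j$ and rescaling, we find that the multiplier $\lambda^{-1}q(\xi/\lambda)\kappa(\xi)$ takes~$G_j$ to a function that tends to zero uniformly.
These multipliers converge to~$q'\kappa$ in the Schwartz space.
Hence the multiplier~$q'\kappa$ annihilates~$G$.

Next let~$\psi$ be as in lemma~\ref{lma:decay} with $x_*=x_j$.
Then
\begin{equation}
\lambda^{5/2}\iint\psi H^4TF_j\,\der x\,\der\theta\to0.
\end{equation}
The same is true with~$F_j$ replaced by the constant~$F_j(x_j)$, whose transform has bounded derivatives.
We subtract the two and substitute $t=\lambda s$ to get
\begin{equation}
\int_{\abs{s}\leq L/(\eps\lambda)}\lambda^4\iint\psi H^4\Big[a\cdot G_j\Big(\frac{\gamma(\lambda s)-x_j}{\lambda}\Big)\Big]\der x\,\der\theta\,\der s\to0.
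\end{equation}
By lemma~\ref{lma:decay} and $\abs{G_j(x)}\leq\abs{x}^{1/2}$, the integrand in~$s$ is at most $C(1+\abs{s})^{-3/2}$.
For fixed~$s$ we move~$H^4$ onto~$\psi$ and see that the integrand converges to $\int K_s\cdot G\,\der x$, where $v=v_p(\theta)$ and
\begin{equation}
K_s(x)=\int\chi(\theta)\big[(Yv\cdot\partial)^4\rho\big](x-sv)\,v\otimes v\,\der\theta.
\end{equation}
The same limit with a fixed test function in place of~$G_j$ shows that $\aabs{K_s}_{L^1}\leq C(1+\abs{s})^{-2}$ when~$K_s$ is regarded as $E^*$-valued.
Also,~$K_s$ is supported in $\abs{x}\leq C(1+\abs{s})$.
Therefore $K=\int_\R K_s\,\der s$ is integrable with the weight $(1+\abs{x})^{1/2}$, and $\int K\cdot G\,\der x=0$.
Translating~$\rho$ turns this into a convolution equation.

Suppose a plane wave $e^{i\xi\cdot x}f$ with $\xi\neq0$ satisfies both families.
Take~$\chi$ supported where $Y(\xi\cdot v)\neq0$.
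The second family gives
\begin{equation}
\int_\R\int e^{is\xi\cdot v}\big(Y(\xi\cdot v)\big)^4\chi(\theta)f(v,v)\,\der\theta\,\der s=0.
\end{equation}
By Fourier inversion this is the integral of $\chi f(v,v)$ over $\{\xi\cdot v=0\}$ against a positive density.
As~$\chi$ and~$Y$ are arbitrary, lemma~\ref{lma:plane}(2) gives $f=d_p'(\xi)W$.
The first family gives $q'(\xi)f=0$, so $f=0$ by~\eqref{eq:invertible}.

Each difference $G(\cdot+x')-G$ is bounded and satisfies both families.
By Wiener's theorem its Fourier transform is supported at the origin, so it is constant.
Thus~$G$ is linear, and the H\"older bound forces $G=0$.
This is again a contradiction.
\end{proof}

We return to the original scale.
Let
\begin{equation}
\mathcal I_\tau(f)=\sup e^{\tau y(p)}\abs{\partial_p^lIf(p,\nu,w)},
\end{equation}
where the supremum is over $\abs{l}\leq4$, $\abs{y(p)}\leq3\delta$ and $(\nu,w)\in\Theta$ with $\abs{\nu}\leq\tau^{-1/2}$.

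\begin{lemma}
\label{lma:linear}
For large~$\tau$ and every $f\in C_0^\infty(\{\abs{y}<\delta\};E)$ there is a smooth one-form~$\omega$, compactly supported in $\{\abs{y}<2\delta\}$, so that
\begin{equation}
\sup e^{\tau y}\abs{f-\pi_g\nabla^s\omega}
\leq
\tau^C\big(\mathcal I_\tau(f)+e^{-c\tau}\aabs{e^{\tau y}f}_{C^1}\big).
\end{equation}
In the scalar case $\sup e^{\tau y}\abs{f}\leq\tau^C\mathcal I_\tau(f)$.
\end{lemma}

\begin{proof}
Let $F=e^y\eps^{-2}S^*f$.
Then $TF(x,\theta)=\eps^{-1}e^{y(x)}If(Sx,\eps\mu,w)$.
Suppose the kernel of~$Q$ is supported in the ball of radius~$R$, let $N=\lfloor\delta\tau/R\rfloor$, and put
\begin{equation}
W=\sum_{j=0}^{N-1}(1-QD)^jQF.
\end{equation}
This one-form is smooth and compactly supported in $\abs{y}<2\delta\tau$.
We have
\begin{equation}
T(F-DW)=TF
\quad\text{and}\quad
Q(F-DW)=(1-QD)^NQF.
\end{equation}
Lemma~\ref{lma:holder} and~\eqref{eq:QD} give
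\begin{equation}
\sup\abs{F-DW}\leq C\big(\aabs{TF}_4+2^{-N}\aabs{F}_{C^{1/2}}\big).
\end{equation}
Define~$\omega$ by $W=e^y\eps^{-2}S^*\omega$.
Then $DW=e^y\eps^{-2}S^*(\pi_g\nabla^s\omega)$, and undoing the scaling only costs powers of~$\tau$.
In the scalar case apply lemma~\ref{lma:holder} directly to $e^yf\circ S$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:local}}

\emph{Step 1: Choice of gauge.}
Choose a basis $\xi^1,\dots,\xi^n$ of null covectors at~$x_0$ with $g^{-1}(\xi^i,\der\phi)>0$.
The hypersurface $\{\phi=0\}$ is noncharacteristic for the eikonal equation $g^{-1}(\der u^i,\der u^i)=0$ at~$\xi^i$, so there are local solutions with $\der u^i(x_0)=\xi^i$.
Let~$\tilde u^i$ solve the eikonal equation of~$\tilde g$ with the same Cauchy data on $\{\phi=0\}$.
Then $\tilde u^i=u^i$ in $\{\phi\geq0\}$.
Both $u=(u^i)$ and $\tilde u=(\tilde u^i)$ are coordinate systems, and we let $\Psi=\tilde u^{-1}\circ u$.

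We replace~$\tilde g$ with the conformal multiple of~$\Psi^*\tilde g$ for which
\begin{equation}
h\coloneqq g-g\tilde g^{-1}g
\end{equation}
satisfies $\tr h=0$.
This changes nothing in $\{\phi\geq0\}$ and preserves both hypotheses.
The gradients $Z_i=\nabla u^i$ are null geodesic vector fields for~$g$.
They form a frame, and
\begin{equation}
\label{eq:gauge}
h(Z_i,Z_i)=0
\quad\text{and}\quad
Z_iy\geq c.
\end{equation}
Also $\tilde g=g+h+O(\abs{h}^2)$.
We must show that $h=0$ near~$x_0$.

Multiply~$h$ with a function of~$y$ which is one for $y\geq-\delta/2$ and is supported in $y>-\delta$.
By~\eqref{eq:cap} the product~$f$ is supported in a small cap, and we extend it by zero.
Let
\begin{equation}
m(s)=\sup_{y\geq s}\abs{f}
\quad\text{and}\quad
\Lambda(\tau)=\sup e^{\tau y}\abs{f}=\sup_se^{\tau s}m(s).
\end{equation}
We may assume $m(-\delta/2)>0$, since otherwise we are done.
From now on constants may depend on~$\tilde g$.

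\emph{Step 2: The transform is quadratically small.}
We claim that if a geodesic~$\beta$ of section~\ref{sec:coordinates} stays in $\{y\geq s\}$, then
\begin{equation}
\label{eq:quadratic}
\abs{\int_{-L}^Lf(\dot\beta,\dot\beta)\,\der t}\leq C\sup_{y\geq s}(\abs{f}+\abs{\nabla f})^2.
\end{equation}
Denote the supremum of $\abs{f}+\abs{\nabla f}$ over $\{y\geq s\}$ by~$\kappa$.
The claim is trivial unless~$\kappa$ is small and~$\beta$ meets~$\spt f$.
In that case $s>-\delta/2$, and $f=h$ near~$\beta$.

Let~$\tilde\beta$ be the $\tilde g$-geodesic with the same position and velocity as~$\beta$ at $t=-L$.
It is null because the metrics agree there.
Gr\"onwall's inequality shows that~$\tilde\beta$ is within~$C\kappa$ of~$\beta$ in~$C^1$.
By~\eqref{eq:convex} and~\eqref{eq:cap} both endpoints of~$\tilde\beta$ lie in $\{\phi>0\}$, so the short $g$-geodesic joining them is null.
Parametrized on $[-L,L]$, it is also within~$C\kappa$ of~$\tilde\beta$ in~$C^1$, as short geodesics depend smoothly on their endpoints.
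It is a critical point of the $g$-energy, with energy zero.
Thus $\int g(\dot{\tilde\beta},\dot{\tilde\beta})\,\der t=O(\kappa^2)$, and
\begin{equation}
0
=
\int_{-L}^L\tilde g(\dot{\tilde\beta},\dot{\tilde\beta})\,\der t
=
\int_{-L}^Lh(\dot\beta,\dot\beta)\,\der t+O(\kappa^2).
\end{equation}
This proves~\eqref{eq:quadratic}.

If a function~$U$ on a half-space has bounded derivatives of all orders, then by interpolation $\sup\abs{\partial^lU}\leq C(\sup\abs{U})^{\vartheta}$ for every~$l$ and every $\vartheta\in(0,1)$.
The constant depends only on~$l$, $\vartheta$ and those bounds.
We apply this first to~$f$.
We then apply it to $If(\cdot,\nu,w)$, which vanishes for $y>C/\tau$ and so extends by zero to a half-space.
With~\eqref{eq:quadratic} and~\eqref{eq:convex} this gives
\begin{equation}
\abs{\partial_p^lIf(p,\nu,w)}\leq Cm\big(y(p)-C/\tau\big)^{7/4}
\end{equation}
for $\abs{l}\leq4$ and $\abs{\nu}\leq\tau^{-1/2}$.
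Hence $\mathcal I_\tau(f)\leq C\Lambda(4\tau/7)^{7/4}$.
Since~$f$ is supported in $y\leq0$, lemma~\ref{lma:linear} provides~$\omega$ so that $f'=f-\pi_g\nabla^s\omega$ satisfies
\begin{equation}
\label{eq:E}
e^{\tau y}\abs{f'}\leq\mathcal E\coloneqq\tau^C\big(\Lambda(4\tau/7)^{7/4}+e^{-c\tau}\big).
\end{equation}

\emph{Step 3: Removing the one-form.}
By~\eqref{eq:gauge}
\begin{equation}
Z_i(\omega(Z_i))=\nabla^s\omega(Z_i,Z_i)=-f'(Z_i,Z_i).
\end{equation}
We integrate this forward along~$Z_i$ until $y=2\delta$, where~$\omega$ vanishes.
This gives $\abs{\omega}\leq C\mathcal Ee^{-\tau y}$ in a fixed neighborhood of~$\spt f$.

Choose $\zeta\in C_0^\infty(\{y>0\})$ with $\int\zeta P\,\der x=P(0)$ for all polynomials~$P$ of degree at most five.
For $p\in\spt f$ and small $\lambda>0$, Taylor's formula and one integration by parts give
\begin{equation}
\begin{split}
\abs{f(p)}
&\leq
\abs{\int(f'+\pi_g\nabla^s\omega)(p+\lambda x)\zeta(x)\,\der x}+C\lambda^6
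\\&\leq
C\big(\lambda^{-1}\mathcal Ee^{-\tau y(p)}+\lambda^6\big).
\end{split}
\end{equation}
Since~$f$ is bounded, the final bound holds for all $\lambda>0$.
Optimizing in~$\lambda$ yields $\abs{f}\leq C(\mathcal Ee^{-\tau y})^{6/7}$, that is, $\Lambda(6\tau/7)\leq C\mathcal E^{6/7}$.

\emph{Step 4: Iteration.}
Let $\bar\Lambda(\tau)=\max(\Lambda(\tau),e^{-c\tau})$ with~$c$ as in~\eqref{eq:E}.
Replacing~$\tau$ with~$7\tau/4$ in the last estimate, we obtain
\begin{equation}
\bar\Lambda(3\tau/2)\leq\tau^{C_1}\bar\Lambda(\tau)^{3/2}
\end{equation}
for some~$C_1$ and all large~$\tau$.
Therefore $B(\tau)=\tau^{2C_1+2}\bar\Lambda(\tau)$ satisfies $B(3\tau/2)\leq B(\tau)^{3/2}$ for large~$\tau$.

The tensor~$f$ is smooth and vanishes for $y\geq0$, so~$\bar\Lambda$ decays faster than any power of~$\tau$.
Fix a large~$\tau_0$ with $B(\tau_0)\leq e^{-1}$.
For $\tau_j=(3/2)^j\tau_0$ induction gives $B(\tau_j)\leq e^{-\tau_j/\tau_0}$, and so
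\begin{equation}
\abs{f}\leq e^{-\tau_j(y+1/\tau_0)}.
\end{equation}
Letting $j\to\infty$ shows that $f=0$ for $y>-1/\tau_0$.
Thus $h=0$ near~$x_0$, and the proof is complete.

\subsection{Remarks}
\label{sec:remarks}

A non-null hypersurface in signature $(2,2)$ is Lorentzian.
An open set of its covectors annihilates no null vector, and lemma~\ref{lma:plane}(2) fails.
We do not know whether theorem~\ref{thm:local} is true in this case.

Let~$g$ and~$\tilde g$ be Riemannian metrics in dimension at least three.
Suppose they agree outside a strictly convex hypersurface and give the same short distances between points of that side.
Theorem~\ref{thm:local} applies to their pseudo-Riemannian products with the Euclidean plane.
By unique continuation the resulting conformal map commutes with the local translations and rotations of the plane.
It is therefore the product of the identity with an isometry between~$g$ and~$\tilde g$.
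This recovers the local rigidity theorem of~\cite{SUV2} for such metrics.

\section{Scattering rigidity on compact manifolds}
\label{sec:global}

Let~$M$ be a compact connected manifold with smooth boundary, and let~$g$ have signature $(n_1,n_2)$ with $n_1\geq3$ and $n_2\geq2$.
We call $(M,g)$ \emph{admissible} if the following hold:
\begin{itemize}
\item
A boundary defining function which is negative inside~$M$ is null convex on~$\partial M$.
\item
There is $\phi\in C^\infty(M)$ which is null convex and has spacelike gradient everywhere.
\end{itemize}

Admissibility is a $C^1$-open condition on the metric.
A ball in the flat space~$\R^{n_1,n_2}$ is admissible with $\phi=x_1+c\abs{x}^2$ for small $c>0$.
Hence so is every small coordinate ball in any manifold of this signature.
Domains with null convex boundary in a product $(M_1\times M_2,g_1-g_2)$ are admissible as soon as the Riemannian manifold~$M_1$ has a strictly convex function without critical points.
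No curvature condition is needed on~$M_2$.

An admissible metric is \emph{non-trapping}: every null geodesic leaves~$M$ in both directions.
Otherwise the null directions would contain a nonempty compact invariant set, and null convexity would fail at a maximum of~$\phi$ on that set.
A null geodesic cannot touch~$\partial M$ from the inside, so it enters and leaves transversally.
The \emph{scattering relation} takes the point and direction of entry to the point and direction of exit.
It does not record lengths of vectors or travel times.

\begin{theorem}
\label{thm:global}
Let $(M,g)$ be admissible, and let~$\tilde g$ be a metric on~$M$ which agrees with~$g$ to infinite order on~$\partial M$.
Suppose every null geodesic of~$\tilde g$ that enters~$M$ also leaves it, and that the two scattering relations are equal.
Then~$\Phi^*\tilde g$ is conformal to~$g$ for a diffeomorphism $\Phi\colon M\to M$ which agrees with the identity to infinite order on~$\partial M$.
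\end{theorem}

\subsection{Proof of theorem~\ref{thm:global}}

Attach a thin open collar to~$M$ to get a manifold~$N$.
Extend~$g$ and~$\phi$, and set $\tilde g=g$ in $N\setminus M$.
We may assume that~$\phi$ keeps its properties in~$N$ and that null geodesics never return to~$M$ after leaving it.

By a conformal map we mean a local diffeomorphism that pulls~$\tilde g$ back to a positive multiple of~$g$.
Two conformal maps on a connected open set are equal if they agree near one point, because they are determined by their $2$-jets~\cite[Chapter~IV]{K}.

Let $U_s=(N\setminus M)\cup\{\phi>s\}$.
We call~$s$ \emph{good} if there is a conformal map $\Phi\colon U_s\to N$ which is the identity outside~$M$ and maps $U_s\cap M$ into~$M$.
Every point of~$U_s\cap M$ is joined to $N\setminus M$ by a null geodesic along which~$\phi$ increases, so~$\Phi$ is unique.
Hence the good numbers form a closed half-line or all of~$\R$, and they include~$\max_M\phi$.
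We will show that if~$s$ is good, then so is some smaller number.
Fix $x_0\in M$ with $\phi(x_0)=s$.

\emph{Step 1: The map does not degenerate at~$x_0$.}
Let $t\mapsto\gamma_u(t)$, $u\in\R^{n-1}$ small, be null geodesics so that $u\mapsto\gamma_u(0)$ parametrizes $\{\phi=s\}$ near $x_0=\gamma_0(0)$.
Choose them so that~$\phi$ has negative derivative along them at $t=0$.
Then $\phi>s$ for $t<0$, and $\gamma_u(t_0)\notin M$ for some $t_0<0$.
Let~$\tilde\gamma_u$ be the $\tilde g$-geodesics with the same data at~$t_0$.
Writing $\Phi^*\tilde g=\Omega g$, we have
\begin{equation}
\label{eq:reparam}
\Phi(\gamma_u(t))=\tilde\gamma_u(\varsigma_u(t))
\quad\text{and}\quad
\varsigma_u'(t)=\Omega(\gamma_u(t))
\end{equation}
for $t_0\leq t<0$, with $\varsigma_u(t_0)=t_0$.

The limit $t_*=\varsigma_0(0-)$ is an interior point of the domain of~$\tilde\gamma_0$.
This is clear if $\gamma_0(t)\notin M$ for all $t\in[t_0,0)$.
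Otherwise~$\gamma_0$ stays in~$M$ from its entry until time~$0$.
So does its image under~$\Phi$, and thus~$t_*$ is at most the finite exit time of~$\tilde\gamma_0$.

Let $R_u=\frac2{n-2}\Ric_g(\dot\gamma_u,\dot\gamma_u)$, and define~$\tilde R_u$ similarly.
The conformal transformation law of the Ricci tensor gives the Schwarzian derivative
\begin{equation}
\{\varsigma_u,t\}=R_u(t)-\tilde R_u(\varsigma_u(t))\varsigma_u'(t)^2.
\end{equation}
Choose real-valued local diffeomorphisms~$P_u$ near~$0$ and~$\tilde P_u$ near~$t_*$, smooth in~$u$, with Schwarzian derivatives~$R_u$ and~$\tilde R_u$.
By the chain rule $\tilde P_u\circ\varsigma_u=m_u\circ P_u$ for a M\"obius transformation~$m_u$.
It depends smoothly on~$u$, being determined by $2$-jets at a fixed negative time close to zero.
As $m_0(P_0(t))$ stays bounded when $t\uparrow0$, the point~$P_0(0)$ is not a pole.
Therefore $\varsigma_u=\tilde P_u^{-1}\circ m_u\circ P_u$ extends smoothly across $(u,t)=(0,0)$ with positive derivative.

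Now~\eqref{eq:reparam} extends~$\Phi$ and~$\Omega$ from $\{\phi>s\}$ to a smooth map~$\bar\Phi$ and a positive function~$\bar\Omega$ near~$x_0$.
By continuity $\hat g=\bar\Omega^{-1}\bar\Phi^*\tilde g$ equals~$g$ in $\{\phi\geq s\}$.
In particular~$\bar\Phi$ is a diffeomorphism and~$\hat g$ is a metric near~$x_0$.

\emph{Step 2: The local data agree.}
Let $p,p'\in\{\phi>s\}$ be close to~$x_0$ and joined by a short null geodesic of~$\hat g$.
If it stays in $\{\phi\geq s\}$, it is a null geodesic of~$g$.
Suppose it does not.
The function~$\phi$ is null convex near~$x_0$ also for~$\hat g$, so it is decreasing at~$p$ and increasing at~$p'$.

Continue the geodesic backward from~$p$ and forward from~$p'$ as a $g$-geodesic.
Both continuations stay in $\{\phi>s\}$ and reach $N\setminus M$.
The image of the whole curve under~$\Phi$ and~$\bar\Phi$ is a null geodesic of~$\tilde g$, up to parametrization.
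Its first and last arcs are the outer ends of the two continuations.
Since the scattering relations are equal, the continuations are parts of a single null geodesic~$\gamma$ of~$g$.

The function $\phi\circ\gamma$ has only one critical point, so~$\gamma$ passes through~$p$ before it and through~$p'$ after it.
When~$p$ and~$p'$ are close to~$x_0$, the direction of~$\gamma$ at~$p$ is almost tangent to the level set.
Then $\phi\circ\gamma$ attains its minimum and rises above~$\phi(p')$ in a short time.
Hence the arc of~$\gamma$ from~$p$ to~$p'$ is short, and the points are null separated for~$g$.

\emph{Step 3: Continuation.}
Theorem~\ref{thm:local} applies to~$g$, $\hat g$ and $\phi-s$.
It gives an injective conformal map $\Phi_0=\bar\Phi\circ\Psi$ on a small ball~$B$ around~$x_0$, with $\Phi_0=\Phi$ in $B\cap\{\phi>s\}$.
Let~$\beta$ be a null geodesic tangent to the level set at~$x_0$.
Apart from~$x_0$, it lies in $\{\phi>s\}$.

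If $x_0\in\partial M$, then~$\beta$ has points outside~$M$ arbitrarily close to~$x_0$.
So~$\Phi_0$ is the identity on an open part of the connected set $B\setminus M$, and hence on all of it.
By injectivity it maps points of~$M$ near~$x_0$ into~$M$.
If~$x_0$ is an interior point, then $\Phi_0\circ\beta$ is a null geodesic of~$\tilde g$ which stays in~$M$ on both sides of~$\Phi_0(x_0)$.
Thus~$\Phi_0(x_0)$ is an interior point, and again points near~$x_0$ are mapped into~$M$.

Cover the compact set $M\cap\{\phi=s\}$ with finitely many such neighborhoods, taken to be products with a common interval in a tubular neighborhood of the level set.
Every component of an overlap meets $\{\phi>s\}$, so the local maps agree.
They extend~$\Phi$ to~$U_{s'}$ for some $s'<s$, and~$s'$ is good.

It follows that all numbers are good.
We obtain a conformal map $\Phi\colon N\to N$ which is the identity outside~$M$ and maps~$M$ into itself.
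It is proper and hence a covering map.
Points outside~$M$ have exactly one preimage, so~$\Phi$ is a diffeomorphism.

\section{The Calder\'on problem for ultrahyperbolic operators}
\label{sec:calderon}

The equation $\Box_gu=0$ has no well-posed standard boundary value problem, so the natural measurement is the set of Cauchy data.
For a second order operator~$P$ on~$M$ it is
\begin{equation}
\mathcal C(P)=\{(u|_{\partial M},\der u|_{\partial M});u\in H^2(M),\ Pu=0\}.
\end{equation}

\begin{theorem}
\label{thm:calderon}
Let $(M,g)$ be admissible, and let~$\tilde g$ be a non-trapping metric on~$M$ which agrees with~$g$ to infinite order on~$\partial M$.
If $\mathcal C(\Box_g)=\mathcal C(\Box_{\tilde g})$, then $\Phi^*\tilde g=g$ for a diffeomorphism $\Phi\colon M\to M$ that fixes the boundary.
\end{theorem}

We use two results of Oksanen, Salo, Stefanov and Uhlmann~\cite[Theorems~1.1 and~1.2]{OSSU}.
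Let~$P_1$ and~$P_2$ be second order operators on~$M$ with real principal symbols and no trapped null bicharacteristics.
Suppose they agree to infinite order on~$\partial M$ and $\mathcal C(P_1)=\mathcal C(P_2)$.
Then maximal null bicharacteristics of~$P_1$ and~$P_2$ with the same initial point have the same endpoint.
If moreover $P_1-P_2$ is multiplication by a function, then this function integrates to zero over all maximal null bicharacteristics.

\subsection{Proof of theorem~\ref{thm:calderon}}

By the first result the scattering relations are equal.
Theorem~\ref{thm:global} gives $\Phi^*\tilde g=b^{4/(n-2)}g$, where $b>0$ and $b=1$ in $N\setminus M$.
Since
\begin{equation}
\Box_{\Phi^*\tilde g}u=b^{-\frac{n+2}{n-2}}(\Box_g-U)(bu),
\qquad
U=\frac{\Box_gb}{b},
\end{equation}
we have $\mathcal C(\Box_g-U)=\mathcal C(\Box_g)$.
By the second result~$U$ integrates to zero over all maximal null geodesics.

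Suppose $U\neq0$, and let~$x_0$ maximize~$\phi$ on~$\spt U$.
We may assume $\phi(x_0)=0$.
In the coordinates of section~\ref{sec:coordinates}, cut~$U$ off to a function~$f$ just as we cut off~$h$.
Consider a geodesic~$\beta$ which meets~$\spt f$ and stays in $\{y\geq-\delta/2\}$.
Both of its ends lie in $\{\phi>0\}$, and beyond them~$\phi$ keeps increasing.
Its continuation therefore never returns to~$\spt U$, and~$f$ integrates to zero over~$\beta$.
By~\eqref{eq:convex} this gives $\mathcal I_\tau(f)\leq Ce^{-\tau\delta/2}$.
Letting $\tau\to\infty$ in the scalar case of lemma~\ref{lma:linear}, we find that $U=0$ near~$x_0$.
This contradiction shows that $\Box_g(b-1)=0$.

Suppose finally that $b\neq1$, and let~$x_0$ maximize~$\phi$ on the support of $b-1$.
The level set through~$x_0$ is noncharacteristic for~$\Box_g$.
For such a hypersurface and a real second order operator, null convexity is H\"ormander's strong pseudoconvexity condition.
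His theorem~\cite[Theorem~28.3.4]{H} then states that a solution vanishing in $\{\phi>\phi(x_0)\}$ vanishes near~$x_0$.
This contradicts the choice of~$x_0$.
Thus $b=1$ and $\Phi^*\tilde g=g$.

\begin{thebibliography}{99}

\bibitem{AS}
D.~Agrawal and P.~Stefanov.
The light ray transform for pseudo-Euclidean metrics.
Preprint, 2025.

\bibitem{ES}
N.~Eptaminitakis and P.~Stefanov.
Scattering rigidity for Hamiltonian systems with an application to Finsler geometry.
arXiv:2603.06877, 2026.

\bibitem{H}
L.~H\"ormander.
\emph{The analysis of linear partial differential operators IV}.
Springer, 1985.

\bibitem{I}
J.~Ilmavirta.
X-ray transforms in pseudo-Riemannian geometry.
\emph{J. Geom. Anal.}, 28:606--626, 2018.

\bibitem{K}
S.~Kobayashi.
\emph{Transformation groups in differential geometry}.
Springer, 1972.

\bibitem{MST}
M.~Mazzucchelli, M.~Salo, and L.~Tzou.
A general support theorem for analytic double fibration transforms.
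Preprint, 2023.

\bibitem{ORS1}
L.~Oksanen, Rakesh, and M.~Salo.
Rigidity in the Lorentzian Calder\'on problem with formally determined data.
Preprint, 2024.

\bibitem{ORS2}
L.~Oksanen, Rakesh, and M.~Salo.
Semiglobal uniqueness for the Lorentzian Calder\'on problem.
arXiv:2608.13116, 2026.

\bibitem{OSSU}
L.~Oksanen, M.~Salo, P.~Stefanov, and G.~Uhlmann.
Inverse problems for real principal type operators.
\emph{Amer. J. Math.}, 146:161--240, 2024.

\bibitem{O}
OpenAI.
Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch.
Preprint, github.com/openai/math, 2026.

\bibitem{R}
W.~Rudin.
\emph{Functional analysis}.
McGraw-Hill, second edition, 1991.

\bibitem{Si}
L.~Simon.
Schauder estimates by scaling.
\emph{Calc. Var. Partial Differential Equations}, 5:391--407, 1997.

\bibitem{S1}
P.~Stefanov.
The Lorentzian scattering rigidity problem and rigidity of stationary metrics.
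\emph{J. Geom. Anal.}, 34:Paper No.~267, 2024.

\bibitem{S2}
P.~Stefanov.
Boundary determination and local rigidity of analytic metrics in the Lorentzian scattering rigidity problem.
Preprint, 2024.

\bibitem{SU}
P.~Stefanov and G.~Uhlmann.
Linearizing non-linear inverse problems and an application to inverse backscattering.
\emph{J. Funct. Anal.}, 256:2842--2866, 2009.

\bibitem{SUV1}
P.~Stefanov, G.~Uhlmann, and A.~Vasy.
Inverting the local geodesic X-ray transform on tensors.
\emph{J. Anal. Math.}, 136:151--208, 2018.

\bibitem{SUV2}
P.~Stefanov, G.~Uhlmann, and A.~Vasy.
Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge.
\emph{Ann. of Math. (2)}, 194:1--95, 2021.

\bibitem{UV}
G.~Uhlmann and A.~Vasy.
The inverse problem for the local geodesic ray transform.
\emph{Invent. Math.}, 205:83--120, 2016.

\bibitem{V}
A.~Vasy.
A semiclassical approach to geometric X-ray transforms in the presence of convexity.
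Preprint, 2020.

\end{thebibliography}

\end{document}
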